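\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{{\bf 1}}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\fp}{f.p.}
\newtheorem{thm}{Theorem}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Lem}[thm]{Lemma}

\title{A Watts formula for the Ising model with free boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a conformal rectangle with free boundary conditions, the plus spins of the critical Ising model may connect both pairs of opposite sides. The probability of this event was measured by Langlands, Lewis and Saint-Aubin. Its counterpart in percolation is given by Watts' formula.

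We compute the scaling limit of this probability in terms of a logarithm and an Euler integral, and prove that it satisfies the differential equation of order 11 proposed by Lapalme and Saint-Aubin. We also obtain the mean number of crossing clusters. The proof uses Euler integrals to count boundary excursions of $\SLE_3(-\frac32,-\frac32)$.
\end{abstract}

\section{Introduction}

Three exact formulae describe how critical percolation crosses a rectangle. Cardy's formula gives the probability of a crossing between two opposite sides (\cite{Ca,Sm}). A second formula of Cardy gives the mean number of crossing clusters (\cite{Ca1}). Watts' formula gives the probability $\pi_{hv}$ that a horizontal and a vertical crossing occur together. It was predicted in \cite{Wa} and proved by Dub\'edat (\cite{D2}); another proof, due to Schramm, is presented in \cite{SW}.

The same questions can be asked for spin clusters of the critical Ising model. Here the boundary conditions affect the measure. When they alternate between plus and minus, the connection probabilities are ratios of multiple SLE partition functions (\cite{BBK,PW}), and some cases with a free arc are treated in \cite{Iz}. More recent exact results concern connectivities of points, on the boundary for conformal loop ensembles (\cite{Cai}) and in the bulk for loop and Potts models (\cite{CJSW}).

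Langlands, Lewis and Saint-Aubin (\cite{LLS}) studied crossings numerically when the whole boundary is free. Lapalme and Saint-Aubin (\cite{LS}) compared improved data with the differential equations given by singular vectors of central charge $1/2$ and weight $0$. The equation of order 6 fitted the probability of a single crossing, but not $\pi_{hv}$. For the latter they tried the next equation, of order 11. This left six parameters to fit, and they found the evidence much less convincing. Benoist, Duminil-Copin and Hongler (\cite{BDH}), building on \cite{HK,CDH}, then proved that the exploration process of the free model converges to $\SLE_3(-\frac32,-\frac32)$. This gives conformal invariance of crossing probabilities. To our knowledge, no formula has been proved or conjectured for $\pi_{hv}$ or for the mean number of crossing clusters.

We compute both. Set
$$\lambda=\frac{\sqrt3}{8\pi},\qquad \beta_1=B(\tfrac14,\tfrac12),\qquad \beta_2=B(\tfrac23,\tfrac23),$$
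where $B$ is the Beta function. For $0<x<1$, let
\begin{equation}\label{defJ}
J(x)=\int\frac{\big[(v_2-v_1)(s+v_1)(s+v_2)\big]^{3/2}\,(u_1u_2)^{2/3}(u_2-u_1)^{8/3}}
{(sv_1v_2)^{1/2}\prod_{k=1}^2\big[(u_k+s)(u_k-v_1)(u_k-v_2)\big]^2}\,ds\,dv_1dv_2\,du_1du_2,
\end{equation}
the domain being $s>0$, $0<v_1<v_2<x$, $1<u_1<u_2$, and let
\begin{equation}\label{defT}
\Theta(x)=\lambda\left(\log\frac1{1-x}-\frac{J(x)}{\beta_1^2\beta_2}\right).
\end{equation}
We show in Theorem \ref{main} that, in a conformal rectangle of cross-ratio $x$,
$$\pi_{hv}(x)=\frac12-\Theta(x)-\Theta(1-x),$$
and that the mean number of plus clusters joining the bottom to the top tends to $\frac12-\Theta(1-x)+\lambda\log\frac1{1-x}$. Theorem \ref{ode} establishes the equation of order 11.

The method comes from Dub\'edat's work on commuting SLEs (\cite{D1}). The generator sends a suitable product of powers to an exact form, so its integrals are local martingales, and these are identified by optional stopping. We need both kinds of screening variables of Dotsenko and Fateev (\cite{DF}); their use for the equation of order 6 was suggested in \cite{LS}. The idea of reading Watts' event from the excursion by which the exploration reaches the opposite side is taken from \cite{D2}.

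This event is not a hitting event, since it depends on where that excursion starts. We write its indicator as the difference of two numbers of excursions and compute the two means. The relation between the three percolation formulae discussed in \cite{Ma} is of the same nature. The main new point is a second exactness property (Lemma \ref{cancel}). The residues between the two kinds of screening variables form an exact differential, and this cancels the singular terms of three Euler integrals of different dimensions. The constant $\lambda$ comes from this cancellation.

Section 2 collects the results that we quote. Section 3 expresses the crossing events through excursions. In Section 4 we construct four Euler integrals, and in Section 5 we study them when the curve touches the boundary. The last section identifies them and derives the formulae and the differential equation.

\section{Background and notations}

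Let $\Omega$ be a Jordan domain with boundary points $a,b,c,d$ in counterclockwise order. The arcs $(ab)$, $(bc)$, $(cd)$, $(da)$ are called bottom, right, top and left. We fix a point $o$ of the right side and map $(\Omega,a,o)$ conformally to $(\H,0,\infty)$. Keeping the same letters, we have $c<d<a=0<b$. The cross-ratio
$$x=[a,b,c,d]=\frac{(b-a)(d-c)}{(c-a)(d-b)}\in(0,1)$$
decreases to $0$ as the extremal distance between bottom and top increases to infinity. Exchanging the two pairs of opposite sides changes $x$ to $1-x$.

The process $\SLE_3(-\frac32,-\frac32)$ is the Loewner chain $\partial_tg_t=2/(g_t-W_t)$, where $L_t\le W_t\le R_t$ start from $0$ and
$$dW_t=\sqrt3\,dB_t-\frac32\left(\frac1{W_t-L_t}+\frac1{W_t-R_t}\right)dt,\qquad dL_t=\frac{2\,dt}{L_t-W_t},\qquad dR_t=\frac{2\,dt}{R_t-W_t}.$$
We use the following standard properties (see \cite{MS,BDH}). The equations hold in integrated form, and the times at which $W_t\in\{L_t,R_t\}$ have zero Lebesgue measure. The chain is generated by a simple curve $\gamma$. It touches each real half-line at arbitrarily small and arbitrarily large distances from $0$, and a.s.\ misses any given non-zero real point. The points $L_t,R_t$ are the images of the extreme real points of $\gamma_{[0,t]}$. For $t>0$, we have $W_t=L_t$ (resp.\ $W_t=R_t$) exactly when $\gamma_t$ is on the negative (resp.\ positive) half-line. An \emph{excursion} of a curve is a piece between two consecutive visits to the boundary.

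Write $b_t=g_t(b)$, and similarly $c_t,d_t$. Let $\tau\le\zeta<\infty$ be the hitting times of $\R\setminus(d,b)$ and $\R\setminus(c,b)$. Two facts follow from comparison of extremal distances.
\begin{itemize}
\item[(E1)] The cross-ratios $[R_t,b_t,c_t,d_t]$, $t<\tau$, and $[R_t,b_t,c_t,L_t]$, $0<t<\zeta$, are non-increasing.
\item[(E2)] As $t\nearrow\tau$, the arc $\gamma_{[t,\tau]}$ is a crosscut of the slit domain which shrinks to $\gamma_\tau$. If it separates two boundary arcs, one of which stays away from $\gamma_\tau$, their cross-ratio tends to $0$. The same holds for $\zeta$.
\end{itemize}

Let $\Omega^\delta$ be the part of $\delta\Z^2$ bounded by a simple lattice loop which converges uniformly to $\partial\Omega$, together with its marked points. We consider the critical Ising model on $\Omega^\delta$ with free boundary conditions. Let $V^\pm$ (resp.\ $H^\pm$) be the event that a nearest-neighbour path of spins $\pm$ joins bottom and top (resp.\ left and right). Let $N^\delta$ be the number of plus clusters that meet both bottom and top. A $\star$-path may also take diagonal steps.

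After sampling the configuration, add spins outside $\Omega^\delta$: minus along the counterclockwise arc from $a$ to $o$, and plus along the other arc. An \emph{explorer} is an interface from $a$ to $o$ in the extended configuration; it has plus spins on its left. The leftmost explorer corresponds to using $\star$-connectivity for minus spins, and the rightmost one to using it for plus spins. The following results are in \cite[Sections 1.2, 1.3 and 4.1]{BDH}. Those stated there for the leftmost explorer hold for the rightmost one by reflection and spin flip.
\begin{itemize}
\item[(I1)] The probabilities of a crossing and of a $\star$-crossing have the same limit.
\item[(I2)] Both explorers converge in law to $\gamma$, uniformly up to reparameterization. In a coupling with a.s.\ convergence, every time at which $\gamma$ is on the boundary is a limit of times at which the explorers are on the boundary.
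\item[(I3)] For each $M>0$ there is $\eta>0$ with the following property. At a stopping time, take a quadrilateral of the slit domain with two opposite sides on its boundary, the other two being at extremal distance at least $M$. If it does not separate the tip from $o$, the conditional probability that the explorer crosses it is at most $1-\eta$.
\end{itemize}

\section{Probabilistic interpretation}

Let $U$ be the number of excursions of $\gamma$ that go from the bottom to the top. Let $\mc E$ be the event that the first visit of $\gamma$ to the top is the end of such an excursion.

\begin{Prop}\label{discrete}
As $\delta\searrow0$,
$$\P(V^+\cap V^-)\longrightarrow2\P(\mc E),\qquad \E(N^\delta)-\P(V^+)\longrightarrow\E(U)-\P(\mc E).$$
\end{Prop}

\begin{proof}
Fix one of the two explorers, with its convention for connectivity, and define $U^\delta,\mc E^\delta$ as for $\gamma$. By (I2), the macroscopic excursions of the explorer converge to those of $\gamma$, and so does its first visit to the top. No excursion of $\gamma$ has an endpoint at a corner, so lattice conventions at the corners play no role, and $(U^\delta,\ind_{\mc E^\delta})$ converges in law to $(U,\ind_{\mc E})$.

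The means converge as well. Fix two disjoint crosscuts of $\Omega$ from the arc $(bo)$ to the left side. When the explorer completes an excursion from bottom to top, follow each crosscut from $(bo)$ until it meets the explorer. The two arcs obtained bound a quadrilateral which separates the remaining part of the bottom from both the tip and $o$. Their extremal distance is bounded below. By (I3), $U^\delta$ has a geometric tail, uniformly in $\delta$.

The clusters that join bottom and top are ordered from left to right. Their signs alternate, and two consecutive ones are separated by one interface joining bottom and top. Orient it with plus spins on its left. Its plus side is attached to the top and its minus side to the bottom, so it is an excursion of the explorer. Conversely, every excursion between these two sides is such an interface. The explorer meets them from left to right, and between a visit to the top and a later upward interface it must use a downward one.

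Hence $\mc E^\delta$ holds if and only if the leftmost of these interfaces exists and is directed upward. Equivalently, there are crossing clusters of both signs and the leftmost one is plus. A spin flip exchanges the signs and the two conventions. So the probability that there are both a plus crossing and a minus $\star$-crossing is the sum of $\P(\mc E^\delta)$ over the two explorers. With (I1), this gives the first limit.

For the rightmost explorer, the number of minus crossing clusters is $\ind_{V^-}+U^\delta-\ind_{\mc E^\delta}$. This number has the law of $N^\delta$, which gives the second limit.
\end{proof}

Note that $U-\ind_{\mc E}$ is the number of excursions from bottom to top that start after $\tau$. We shall compute its mean and that of $U$.

\section{Formal solutions}

Consider marked points $c<d<L<W<R<b$. The generator of their motion is
$$\mc A=\frac32\partial_W^2-\frac32\left(\frac1{W-L}+\frac1{W-R}\right)\partial_W+\sum_{z\in\{L,R,b,c,d\}}\frac2{z-W}\partial_z.$$
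To real points $z_i$ with charges $\rho_i$ we attach the product and the weights
$$\Pi=\prod_{i<j}|z_i-z_j|^{\rho_i\rho_j/6},\qquad h_i=\frac{\rho_i(\rho_i+1)}{12}.$$
The relation between such products and $\SLE_\kappa(\rho)$ is classical, see \cite{Ky}. Let $Z$ be the product for $L,W,R$ with charges $-\frac32,2,-\frac32$.

We define four functions by integrating $\phi=\Pi/Z$. The points in $\Pi$ are the marked points, some variables $v_i$ of charge $3$, and some variables $u_k$ of charge $-4$. The charge of $W$ is $2$ and that of $c$ is $0$. The other charges and the domains are as follows.
$$\renewcommand{\arraystretch}{1.25}
\begin{array}{c|cccc|l}
 &d&L&R&b&\text{domain of integration}\\ \hline
D&0&\frac12&\frac12&0&c<u<L\\
P&0&\frac12&-\frac32&-1&c<u<L,\quad R<v<b\\
I&0&\frac12&-\frac32&0&c<u_1<u_2<L,\quad R<v_1<v_2<b\\
\widehat J&-1&-\frac32&-\frac32&0&c<u_1<u_2<d<v_0<L,\quad R<v_1<v_2<b
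\end{array}$$
The first three functions do not involve $d$. In every case the total charge is $-1$. The integration variables have weight $1$, the points $b,c,d$ have weight $0$, and $L,W,R$ have the same weights in $\Pi$ as in $Z$.

Since $\sum_{j\ne i}\rho_i\rho_j/6=-2h_i$, the four integrals are M\"obius invariant. For $D,P,I$ we send $(L,W,R,b,c)$ to $(\infty,-w,0,x,1)$. For $\widehat J$ we send $(d,L,W,R,b,c)$ to $(\infty,-\ell,-w,0,x,1)$, so that $0\le w\le\ell$, and we put $s=-v_0$. In this section and the next, $x$ denotes this variable coordinate. On $\{0<v_1<v_2<x,\ 1<u_1<u_2\}$, let
$$d\omega=\frac{(v_1v_2)^{-3/4}(v_2-v_1)^{3/2}\,u_1u_2(u_2-u_1)^{8/3}}{\prod_{i,k}(u_k-v_i)^2}\,dv_1dv_2\,du_1du_2.$$
Then
\begin{align*}
D&=w^{2/3}\int_1^\infty\frac{du}{(u+w)^{4/3}u^{1/3}},\\
P&=\frac{x^{1/4}}{(x+w)^{1/3}}\int_0^x\frac{(v+w)\,dv}{v^{3/4}(x-v)^{1/2}}\int_1^\infty\frac{u(u-x)^{2/3}\,du}{(u+w)^{4/3}(u-v)^2},\\
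I&=\int\prod_{k=1}^2\frac{v_k+w}{(u_k+w)^{4/3}}\,d\omega,\\
\widehat J&=\int_\ell^\infty\frac{(s-w)\,ds}{s^{3/4}(s-\ell)^{3/4}}\int\prod_{k=1}^2\frac{(v_k+w)(v_k+s)^{3/2}(u_k+\ell)}{(v_k+\ell)^{3/4}(u_k+w)^{4/3}(u_k+s)^2}\,d\omega.
\end{align*}
At $\ell=w=0$, the last integral is $J(x)$. We first check convergence.

\begin{Lem}\label{bounds}
For $x_0<1$ there is a constant $C$ such that, for $0<x\le x_0$ and $0\le w\le\ell$,
$$D+P\le C\left(\frac{x+w}{1+w}\right)^{2/3},\qquad I+\widehat J\le Cx^2.$$
\end{Lem}

\begin{proof}
We have $u-v\ge(1-x_0)u$ and
\begin{equation}\label{basic}
\int_1^\infty(u+w)^{-4/3}u^{-1/3}du\le C(1+w)^{-2/3}.
\end{equation}
This gives the bounds on $D$ and $P$. The density of $\omega$ is at most
$$C(v_1v_2)^{-3/4}(v_2-v_1)^{3/2}\,u_1^{-3}u_2^{-1/3},$$
and the factor in $v_1,v_2$ has integral $Cx^2$. Use $v_k+w\le1+w\le u_1+w$, and (\ref{basic}) for $u_2$, to bound $I$.

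For $\widehat J$, note that $(v+w)(v+\ell)^{-3/4}(v+s)^{3/2}$ increases with $v$, and so is at most its value at $v=1$. Since $u_1+\ell\le u_1(1+\ell)$, the integral in $u_1$ is at most $(1+\ell)(1+w)^{-4/3}(1+s)^{-2}$. Write $\widehat J=\widehat J_1+\widehat J_2$, where the factor $u_2+\ell$ is replaced by $\ell$ in $\widehat J_1$ and by $u_2$ in $\widehat J_2$. The integrals in $u_2$ are at most $C\ell(1+w)^{-2/3}(1+s)^{-2}$ and $C(1+s)^{-5/3}$ respectively. Finally $(s-w)s^{-3/4}\le(1+s)^{1/4}$. We get
\begin{align}
\widehat J_1&\le\frac{Cx^2\ell}{(1+\ell)^{1/2}}\int_\ell^\infty\frac{ds}{(s-\ell)^{3/4}(1+s)^{3/4}}\le Cx^2,\nonumber\\
\widehat J_2&\le\frac{Cx^2(1+w)^{2/3}}{(1+\ell)^{1/2}}\int_\ell^\infty\frac{ds}{(s-\ell)^{3/4}(1+s)^{5/12}}\le Cx^2\left(\frac{1+w}{1+\ell}\right)^{2/3},\label{J2}
\end{align}
and the lemma follows.
\end{proof}

\begin{Lem}\label{exact}
The functions $D,P,I,\widehat J$ are smooth and annihilated by $\mc A$. On $\{L<R\}$, the functions $P,I,\widehat J$ extend smoothly to $W=R$, and $\widehat J$ extends smoothly to $W=L$.
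\end{Lem}

\begin{proof}
If $W$ has charge $2$ and the other points $z_i$ have arbitrary charges, then
$$\left(\frac32\partial_W^2+\sum_i\left(\frac2{z_i-W}\partial_{z_i}-\frac{2h_i}{(z_i-W)^2}\right)\right)\Pi=0.$$
Indeed, after division by $\Pi$, the coefficient of $(z_i-W)^{-2}$ is $\frac{\rho_i}2(\frac{\rho_i}3-1)+\frac23\rho_i-2h_i=0$, and that of $(z_i-W)^{-1}(z_j-W)^{-1}$ is $\frac13\rho_i\rho_j-\frac13\rho_i\rho_j=0$. Apply this to $\Pi=\phi Z$ and to $Z$. In view of the weights,
\begin{equation}\label{stokes}
\mc A\phi=-\sum_y\partial_y\left(\frac{2\phi}{y-W}\right),
\end{equation}
where $y$ runs over the integration variables.

To differentiate an integral in the marked points other than $W$, move these points and the integration variables together by a smooth family $f$ of diffeomorphisms, defined near these points and the intervals of integration. After a change of variables the domain is fixed. The integrand is multiplied by a smooth positive function, since the quotients $(f(z)-f(z'))/(z-z')$ are smooth and positive. So the integral is smooth and can be differentiated under the integral sign. If $f$ is the flow of $2/(z-W)$, the change of variables contributes exactly $\sum_y\partial_y(2\phi/(y-W))$. By (\ref{stokes}), the integral is annihilated by $\mc A$.

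If $R$ has charge $-\frac32$, the power of $R-W$ cancels in $\Pi/Z$. The variables that can approach $R$ interact with $W$ only through the polynomial factors $v_i-W$. This gives smoothness at $W=R$, and the same argument applies to $\widehat J$ at $W=L$.
\end{proof}

To obtain local martingales we need a condition on the faces $W=L$ and $W=R$. Let $F$ be continuous on $\{L\le W\le R,\ L<R\}$, and smooth with $\mc AF=0$ for $L<W<R$. We call $F$ \emph{regular at $L$} if $F_0=F|_{W=L}$ is smooth and $F-F_0=O(W-L)$ locally uniformly. Regularity at $R$ is defined in the same way. We write $F(t)$ for the value of $F$ along the process.

\begin{Lem}\label{reflect}
Started at a positive stopping time, $F(t)$ is a local martingale until one of its marked points is swallowed or the process reaches a face at which $F$ is not regular.
\end{Lem}

\begin{proof}
Away from the faces this is It\^o's formula. Suppose that $F$ is regular at $L$, and put $Y=W-L$. By localization we may assume that the process stays in a compact set on which $W<R$, and that the time and $\int dt/Y_t$ are bounded. Let $\chi^\eps$ be the indicator of the time intervals that run from a zero of $Y$ to the next passage at $\eps$, and let $n_\eps$ be the number of completed intervals.

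The increments of $F(t)$ outside these intervals form a local martingale. At any time, the sum of the increments inside them is at most
$$C\int\chi^\eps_t\,(1+Y_t^{-1})\,dt+C\eps(n_\eps+1)$$
in absolute value. Moreover $\eps n_\eps\le\int\chi^\eps_t\,dY_t$. Now $\chi^\eps_t\le\ind_{Y_t\le\eps}$ tends to $0$ for a.e.\ $t$, and $Y$ is an It\^o process. So the bound tends to $0$ in $L^1$, and the localized process $F(t)$ is an $L^1$ limit of martingales.
\end{proof}

\section{Boundary behaviour}

The functions $D,P,I$ have terms of order $(W-L)^{2/3}$ at $W=L$. We now find a combination in which these terms cancel. Set
$$G_+=\frac{P+\lambda I}{\beta_1\beta_2},\qquad G_-=G_+-\frac D{\beta_2}.$$
The boundary values will be expressed through
$$\nu(v_1,v_2)=\frac{(v_1v_2)^{-3/4}(v_2-v_1)^{3/2}}{(1-v_1)^2(1-v_2)^2},\qquad
K(x)=\int_0^x\frac{dz}z\iint_{0<v_1<v_2<z}\nu,\qquad m=\frac\lambda{\beta_1}K.$$
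As $v_2\nearrow1$, the integral $\int_0^{v_2}v_1^{-3/4}(v_2-v_1)^{3/2}(1-v_1)^{-2}dv_1$ increases to $\beta_1$. Also $K'(x)=O(x)$ at $0$. Hence
\begin{equation}\label{mlog}
(1-x)m'(x)\text{ is bounded on }(0,1)\text{ and tends to }\lambda\text{ as }x\nearrow1.
\end{equation}

\begin{Lem}\label{cancel}
(i) $G_+$ is regular at $R$, and $G_+=G_-$ when $W=R$.\\
(ii) $G_-$ is regular at $L$. When $W=L$, we have $G_-=m(x)$ and $G_+=1+m(x)$.
\end{Lem}

\begin{proof}
(i) This follows from Lemma \ref{exact} and the fact that $D=0$ at $w=0$.

(ii) Locally, $1/w$ is comparable to $W-L$, and $x$ does not depend on $W$. So we expand as $w\to\infty$, with $x$ in a compact subset of $(0,1)$.

Suppose that $f(u)=u^{-1/3}(1+O(u_0/u))$ for $u\ge u_0$, and define the finite part $\fp\int_{u_0}^\infty f$ as the limit of $\int_{u_0}^Xf-\frac32X^{2/3}$ when $X\to\infty$. Then, for all $w>0$,
\begin{equation}\label{expand}
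w^{2/3}\int_{u_0}^\infty\frac{f(u)\,du}{(u+w)^{4/3}}=\beta_2+w^{-2/3}\fp\int_{u_0}^\infty f+O(u_0/w),
\end{equation}
and the left-hand side is bounded. To see this, scale to $u_0=1$. For $f=u^{-1/3}$, the same integral over $(0,\infty)$ equals $\beta_2$, and one expands the part over $(0,1)$. For the remainder, use $\int_1^\infty\min(1,u/w)u^{-4/3}du=O(w^{-1/3})$.

Apply (\ref{expand}) to $D$ and $P$ with $u_0=1$, and to the variable $u_2$ in $I$ with $u_0=u_1$. In the last case, we first replace $(1+u_1/w)^{-4/3}$ by $1$, which also costs $O(u_1/w)$. These errors are integrable against the weight $O(u_1^{-3})$. Rescaling the other variables by $u$, or by $u_1$, we obtain
\begin{align*}
D&=\beta_2+w^{-2/3}\fp\int_1^\infty u^{-1/3}du+O(1/w),\\
P&=\beta_1\beta_2+w^{-2/3}\fp\int_1^\infty u^{-1/3}g(x/u)\,du+O(1/w),\\
I&=\beta_2K(x)+w^{-2/3}\int_1^\infty u^{-1/3}k(x/u)\,du+O(1/w).
\end{align*}
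Here the finite part is extended by linearity, and
\begin{gather*}
g(z)=\int_0^zA(v,z)\,dv,\qquad A(v,z)=\frac{z^{1/4}(1-z)^{2/3}}{v^{3/4}(1-v)^2|z-v|^{1/2}},\\
k(z)=\iint_{0<v_1<v_2<z}\nu(v_1,v_2)\left(\fp\int_1^\infty\frac{u(u-1)^{8/3}\,du}{(u-v_1)^2(u-v_2)^2}\right)dv_1dv_2.
\end{gather*}
It is therefore enough to prove that
\begin{equation}\label{key}
g+\lambda k=\beta_1.
\end{equation}

Let $r(u)=u(u-v_1)^{-2}(u-v_2)^{-2}$. For non-integer $\alpha\in(-1,2)$, a keyhole contour gives
$$\int_1^\infty(u-1)^\alpha r(u)\,du=-\frac\pi{\sin\pi\alpha}\sum_{i=1}^2\mathop{\rm Res}_{u=v_i}(1-u)^\alpha r(u).$$
The continuation of the left-hand side to $\alpha=8/3$ is the finite part. With $p(v)=v(1-v)^{8/3}$, the residue at $v_i$ is then $\partial_{v_i}f_i$, where $f_i=p(v_i)/(v_2-v_1)^2$. As a function of $v_i$, the weight $\nu$ is proportional to $f_i^{-3/4}$. So each residue, multiplied by $\nu$, is a derivative:
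$$\nu\,\partial_{v_2}f_2=4\,\partial_{v_2}A(v_1,v_2),\qquad \nu\,\partial_{v_1}f_1=4\,\partial_{v_1}A(v_2,v_1).$$
Since $4\pi\lambda=\sin(8\pi/3)$, it follows that
$$-\lambda k(z)=\iint_{0<v_1<v_2<z}\big(\partial_{v_2}A(v_1,v_2)+\partial_{v_1}A(v_2,v_1)\big)\,dv_1dv_2.$$
The integrand is absolutely integrable, as the sum of the two residues is bounded. We apply Stokes' formula on the part where $v_2-v_1>\eps$. The side $v_1=0$ contributes nothing, and the contribution of the side $v_2=z$ tends to $g(z)$. The third side contributes
$$\int_0^{z-\eps}\big(A(v+\eps,v)-A(v,v+\eps)\big)dv=-\int_0^{z-\eps}\frac{\eps^{-1/2}\,(p(v+\eps)-p(v))\,dv}{(v(v+\eps))^{3/4}(1-v)^2(1-v-\eps)^2}.$$
Put $v=\eps y$. By dominated convergence, this tends to $-p'(0)\int_0^\infty(y(1+y))^{-3/4}dy=-\beta_1$. This proves (\ref{key}).
\end{proof}

The function $K$ is also a boundary value of the fivefold integral.

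\begin{Lem}\label{limits}
Let $x$ tend to $x_*\in(0,1)$.\\
(i) If $\ell\to0$, then $\widehat J\to J(x_*)$.\\
(ii) If $w\to\infty$ and $w/\ell\to0$, then $\widehat J\to\beta_1\beta_2K(x_*)$.
\end{Lem}

\begin{proof}
(i) Take $s-\ell$ as a variable. The estimates in the proof of Lemma \ref{bounds} then give dominated convergence.

(ii) By (\ref{J2}), $\widehat J_2\to0$. In $\widehat J_1$, put $s=\ell y$ and $u_2=wz$. The powers of $\ell$ and $w$ cancel, and the integrand tends to
$$\frac1{(y(y-1))^{3/4}}\cdot\frac1{z^{1/3}(1+z)^{4/3}}\cdot\frac{(v_1v_2)^{-3/4}(v_2-v_1)^{3/2}\,u_1}{(u_1-v_1)^2(u_1-v_2)^2},\qquad y>1,\ z>0.$$
By the same estimates, for $\ell\ge w\ge1$ it is at most $Cu_1$ times this expression, which is integrable. The three factors have integrals $\beta_1$, $\beta_2$ and $K(x_*)$.
\end{proof}

\section{Explicit solutions}

\subsection{Counting excursions}

The boundary values in Lemma \ref{cancel} allow us to switch between $G_-$ and $G_+$ each time the curve changes sides.

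\begin{Prop}\label{count}
Let $\sigma$ be a stopping time, and let $U_c$ be the number of excursions from $(a,b)$ to $(c,a)$ that start after $\sigma$. On the event $\{0<\sigma<\zeta,\ W_\sigma=L_\sigma\}$,
$$\E(U_c\,|\,\mc F_\sigma)=m([R_\sigma,b_\sigma,c_\sigma,L_\sigma]).$$
\end{Prop}

\begin{proof}
Put $\sigma_0=\sigma$. Let $\sigma_{2j+1}$ be the first time after $\sigma_{2j}$ at which $W=R$, and $\sigma_{2j+2}$ the first time after $\sigma_{2j+1}$ at which $W=L$. These times do not accumulate, because $R-L$ increases. Also, $U_c$ is the number of $j\ge1$ such that $\sigma_{2j}<\zeta$. For $\sigma\le t<\zeta$, define
$$M_t=j+G_-(t)\quad\text{on }[\sigma_{2j},\sigma_{2j+1}),\qquad M_t=j+G_+(t)\quad\text{on }[\sigma_{2j+1},\sigma_{2j+2}).$$
By Lemmas \ref{reflect} and \ref{cancel}, $M$ is a continuous local martingale, and $M_\sigma$ is the right-hand side of the statement. By (E1) and Lemma \ref{bounds}, $G_\pm(t)$ are bounded by an $\mc F_\sigma$-measurable constant.

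As $t\nearrow\zeta$, the arc $\gamma_{[t,\zeta]}$ separates the boundary arcs corresponding to $(W_t,b_t)$ and $(c_t,L_t)$. Their cross-ratio is $(x+w)/(1+w)$ in the coordinates of Section 4, and it tends to $0$ by (E2). Since $x\le(x+w)/(1+w)$, Lemma \ref{bounds} gives $G_\pm(t)\to0$. Apply optional stopping along a localizing sequence. We conclude by monotone convergence for the counter $j$ and bounded convergence for $G_\pm$.
\end{proof}

From now on, $x=[a,b,c,d]$ is again the cross-ratio of the initial rectangle, and $x_t=[R_t,b_t,c_t,d_t]\le x$.

\begin{Prop}\label{means}
We have
$$\E(U)=\lambda\log\frac1{1-x},\qquad \E(U-\ind_{\mc E})=\frac{\lambda J(x)}{\beta_1^2\beta_2}.$$
In particular, $\P(\mc E)=\Theta(x)$.
\end{Prop}

\begin{proof}
Let $\sigma$ be the first time after $\eps$ at which $W=L$; it tends to $0$ a.s.\ with $\eps$. Proposition \ref{count} also applies with $(d,\tau)$ in place of $(c,\zeta)$. On $\{\sigma<\tau\}$ we have $U=U_c-U_d$, so that
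$$\E(U\,|\,\mc F_\sigma)=m(y_c)-m(y_d),\qquad y_c=[R_\sigma,b_\sigma,c_\sigma,L_\sigma],\quad y_d=[R_\sigma,b_\sigma,d_\sigma,L_\sigma].$$
These cross-ratios satisfy $(1-y_c)/(1-y_d)=1-x_\sigma$. As $\eps\searrow0$, both tend to $1$, and $x_\sigma\to x$. By (\ref{mlog}), the difference $m(y_c)-m(y_d)$ is at most $C\log\frac1{1-x}$ and tends to $\lambda\log\frac1{1-x}$. Taking expectations on $\{\sigma<\tau\}$ and letting $\eps\searrow0$ gives the first formula.

Let $\mc T$ be the event that $\gamma_\tau$ is on the top. Outside $\mc T$ we have $U=0$. On $\mc T$, the points $d_t,L_t,W_t$ have a common limit as $t\nearrow\tau$, while $c_t,R_t,b_t$ stay apart from it and from each other. So $x_t$ tends to $x_\tau=[R_\tau,b_\tau,c_\tau,L_\tau]>0$. Proposition \ref{count} at time $\tau$ gives
$$\E(U-\ind_{\mc E})=\frac\lambda{\beta_1}\E\big(K(x_\tau)\ind_{\mc T}\big).$$

By (E1) and Lemmas \ref{bounds}, \ref{exact} and \ref{reflect}, $\widehat J(t)$ is a bounded martingale for $0<t<\tau$. By Lemma \ref{limits}(i), it tends to $J(x)$ as $t\searrow0$. It remains to find its limit at $\tau$. Outside $\mc T$, (E2) gives $x_t\to0$, so that $\widehat J(t)\to0$ by Lemma \ref{bounds}. On $\mc T$ we have $w\to\infty$. Moreover $\gamma_{[t,\tau]}$ separates the arcs corresponding to $(d_t,L_t)$ and $(W_t,R_t)$, so their cross-ratio $w/\ell$ tends to $0$. By Lemma \ref{limits}(ii) and optional stopping,
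$$J(x)=\beta_1\beta_2\,\E\big(K(x_\tau)\ind_{\mc T}\big),$$
which gives the second formula.
\end{proof}

\subsection{Crossing formulae}

\begin{thm}\label{main}
Consider the critical Ising model on $\Omega^\delta$ with free boundary conditions. Let $x$ be the cross-ratio of $(\Omega,a,b,c,d)$, and let $\Theta$ be given by (\ref{defJ}) and (\ref{defT}). As $\delta\searrow0$,
\begin{align*}
\P(H^+\cap V^+)&\longrightarrow\pi_{hv}(x)=\frac12-\Theta(x)-\Theta(1-x),\\
\P(V^+\cap V^-)&\longrightarrow2\Theta(x),\\
\E(N^\delta)&\longrightarrow\frac12-\Theta(1-x)+\frac{\sqrt3}{8\pi}\log\frac1{1-x}.
\end{align*}
\end{thm}

\begin{proof}
The second limit follows from Propositions \ref{discrete} and \ref{means}. Relabelling the corners gives $\P(H^+\cap H^-)\to2\Theta(1-x)$.

By planar duality, $H^\pm$ fails exactly when there is a vertical $\star$-crossing of the opposite sign. By (I1), $H^\pm$ is thus the complement of $V^\mp$, up to an event of vanishing probability. In the same sense, the four events
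$$V^+\cap V^-,\qquad H^+\cap H^-,\qquad H^+\cap V^+,\qquad H^-\cap V^-$$
form a partition. The last two have the same probability, and the first limit follows.

Finally, $\P(V^+)=\P(H^+\cap V^+)+\P(V^+\cap V^-)+o(1)$. By Proposition \ref{discrete}, $\E(N^\delta)$ tends to $\pi_{hv}(x)+\Theta(x)+\E(U)$, which is the third limit.
\end{proof}

The following comparison is only a check and is not used in the proofs. As $x\searrow0$, the integral (\ref{defJ}) factorizes. The variables $v_1,v_2$ give $\frac{3\pi}{20}x^{5/2}$. The other three give $\frac{3\pi}7\beta_2$, by a residue computation in $s$ followed by Beta integrals. For a rectangle of width $r$ and height $1$ we have $x\sim16e^{-\pi/r}$. Keeping only the leading term of $J$ gives the approximation
$$2\Theta(x)\approx\frac{\sqrt3}{4\pi}\left(\log\frac1{1-x}-\frac{9\pi^2}{140\beta_1^2}\big(16e^{-\pi/r}\big)^{5/2}\right).$$
After a quarter turn, this is the quantity $\pi_h-\pi_{hv}$ of \cite[Table 3]{LS}, measured there on the triangular lattice with errors of a few units in the fourth decimal.
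$$\begin{array}{l|ccccc}
r&0.6186&0.7423&0.8660&0.9897&1.155\\ \hline
\text{approximation}&0.0137&0.0319&0.0583&0.0913&0.1424\\
\text{measurement}&0.0136&0.0320&0.0583&0.0910&0.1423
\end{array}$$
For the square, the approximation gives $\pi_{hv}\approx0.4057$. The two nearest measurements are $0.4059$ and $0.4058$.

\subsection{The equation of order 11}

Let $M_h$ be the Verma module of the Virasoro algebra with central charge $1/2$ and highest weight vector $e_h$ of weight $h$. In a Verma module, a singular vector of a given level is unique up to a scalar (see \cite{IK}). The module $M_0$ has one at level 11. Write it as $Se_0$, where $S$ is a polynomial in the generators $L_{-k}$, $k\ge1$. Let $L_{-k}$ act on functions of $a,b,c,d$ by
\begin{equation}\label{witt}
-\sum_{z\in\{a,b,d\}}(z-c)^{1-k}\partial_z.
\end{equation}
For a function $f$ of the cross-ratio, $Sf=0$ is an ordinary differential equation of order 11 with rational coefficients. This is the equation proposed in \cite[Section 3.2]{LS}.

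\begin{thm}\label{ode}
The function $\pi_{hv}$ satisfies $S\pi_{hv}=0$. So do the other two limits in Theorem \ref{main}.
\end{thm}

\begin{proof}
The operators (\ref{witt}) annihilate constants and are symmetric in $b$ and $d$. Exchanging these points changes $x$ to $1-x$. So it suffices to treat $\log\frac1{1-x}$ and $J(x)$. Both are integrals of products $\Pi$ in which $c$ has charge $0$. The first is $\int_a^b\int_c^d(u-v)^{-2}du\,dv$. The second has charge $-1$ at $a$ and $d$, charge $0$ at $b$, and domain $c<u_1<u_2<d<v_0<a<v_1<v_2<b$.

By translation invariance, $L_{-1}$ acts on them as $\partial_c$. Up to sign, the result is the integral over the remaining variables, with $u$ or $u_1$ fixed at $c$. It is an Euler integral in which $c$ has charge $-4$.

Consider in general a product $\Pi$ with charge $\rho$ at $c$ and charges $\rho_i$ at points $z_i$. Put $p_k=\sum_i\rho_i(z_i-c)^{-k}$ and
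$$\mc L_{-k}=\sum_i\left((k-1)h_i(z_i-c)^{-k}-(z_i-c)^{1-k}\partial_{z_i}\right).$$
For a polynomial $Q$ in $p_1,p_2,\dots$, logarithmic differentiation gives
$$\Pi^{-1}\mc L_{-k}(\Pi Q)=\frac1{12}\Big((k-1-2\rho)p_k+\sum_{j=1}^{k-1}p_jp_{k-j}\Big)Q+\sum_{j\ge1}jp_{j+k}\frac{\partial Q}{\partial p_j}.$$
This is the action of $L_{-k}$ in the Fock module of central charge $1/2$ and weight $h=\rho(\rho+1)/12$. By the determinant formula of \cite{TK,Fr}, the homomorphism from $M_h$ to this module that sends $e_h$ to $1$ has a kernel at level $n$ if and only if
$$\rho=2(i-1)-\tfrac32(j-1)\quad\text{for some integers }i,j\ge1\text{ with }ij\le n.$$
For $\rho=-4$ we have $h=1$, and this first happens at level 10, with $(i,j)=(2,5)$. The kernel is a submodule, so a non-zero element $S'e_1$ of level 10 in it is singular. Since $L_{-1}e_0$ generates a copy of $M_1$ in $M_0$, we may take $S=S'L_{-1}$. By construction, $S'$ annihilates $\Pi$ when it acts through the operators $\mc L_{-k}$.

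It remains to integrate this identity. In $\mc L_{-k}$, the terms of $a,b,d$ form the operator (\ref{witt}). The term of an integration variable $y$ is the derivative $-\partial_y\big((y-c)^{1-k}\,\cdot\,\big)$. The only variable that can approach $c$ is $u_2$, with the non-integer exponent $8/3$. Replace its segment $(c,c+\eps)$ by the counterclockwise circle of radius $\eps$ around $c$, starting at $c+\eps$, with coefficient $(e^{16i\pi/3}-1)^{-1}$. This does not change the integral. The new chain avoids $c$, and the boundary terms of a derivative cancel at $c+\eps$. At the other endpoints, the change of variables of Lemma \ref{exact} applies.

Hence, for every $Q$, the operator (\ref{witt}) sends $\int\Pi Q$ to $\int\mc L_{-k}(\Pi Q)$. Iterating, we see that $S'$ annihilates both $\partial_c\log\frac1{1-x}$ and $\partial_cJ(x)$.
\end{proof}

The argument gives the mean of $N^\delta$ but not its limiting law. The total charge is unchanged if one adds four variables $v$ and three variables $u$. We do not know whether the integrals obtained in this way compute the higher moments.

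\end{document}
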